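\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Tw}{\operatorname{Tw}}

\begin{document}
\title{Handlebody groups have no distance formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the handlebody group of genus $g\geq 4$ has no quasi-isometric embedding into a CAT(0) space, a finite product of hyperbolic spaces or a hierarchically hyperbolic space. For $g\geq 5$ it has none into $L^1$ or any other complex uniformly convex Banach space. Both statements remain true if the projection to $\Out(F_g)$ is allowed as an additional coordinate.
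\end{abstract}

\maketitle

\section{Introduction}

A \emph{handlebody} $H$ of genus $g$ is an orientable three-manifold obtained by attaching $g$ one-handles to a ball. Its mapping class group $\Map(H)$ is the \emph{handlebody group}. This group is finitely generated \cite{S77}, and we write $|\gamma|$ for the word length of $\gamma\in \Map(H)$. It is a subgroup of the mapping class group $\Mod(\partial H)$, and its action on $\pi_1(H)=F_g$ defines a surjection
\[\pi:\Map(H)\to \Out(F_g).\]
The kernel of $\pi$ is the \emph{twist group} $\Tw(H)$. It contains the Dehn twist about the boundary of every disk in $H$.

The \emph{distance formula} of Masur and Minsky \cite{MM00} estimates word length in $\Mod(\partial H)$ by a sum of distances in hyperbolic graphs. The structure behind it is axiomatized by \emph{hierarchically hyperbolic spaces} \cite{BHS19}, which are examples of \emph{coarse median spaces of finite rank}. The formula also has a version which does not refer to specific graphs: the mapping class group embeds quasi-isometrically into a finite product of hyperbolic spaces \cite{BBF15}, and even of quasi-trees \cite{BBF21}.

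A basic problem about handlebody groups is whether their word metric has such a description. Two ingredients are available. The disk graph of $H$ is hyperbolic \cite{MS13}, and stabilizers of disks are undistorted \cite{He21}. However, Hamenst\"adt \cite{H23} proved that the disk graph of a handlebody with two spots contains quasi-flats, so the natural induction breaks down after cutting along one disk. The following is known about the group itself.

\begin{theo}[Hamenst\"adt and Hensel \cite{HH12,HH21}]\label{known}
\
\begin{enumerate}
\item For $g\geq 2$ the inclusion $\Map(H)\to \Mod(\partial H)$ is exponentially distorted.
\item For $g=2$ the group $\Map(H)$ acts properly and cocompactly on a CAT(0) cube complex. For $g\geq 3$ its Dehn function is exponential.
\end{enumerate}
\end{theo}

In particular, $\Map(H)$ is not hierarchically hyperbolic for $g\geq 3$ (see \cite{C22} and the survey \cite{AHHW25}). But none of these results excludes a distance formula with some other choice of hyperbolic spaces. For example, a lattice in Sol has exponential Dehn function and embeds quasi-isometrically into $\mathbb H^2\times \mathbb H^2$. Moreover, the exponential lower bound for the Dehn function is inherited from $\Out(F_g)$. One may therefore hope for a formula in which the distance in $\Out(F_g)$ appears as one term and all other terms are hyperbolic.

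Our first main result rules out both possibilities.

\begin{theo}\label{cat}
Let $g\geq 4$, and let $X$ be a CAT(0) space or a geodesic coarse median space of finite rank. Then there is no map $f:\Map(H)\to X$ for which
\[(\pi,f):\Map(H)\to \Out(F_g)\times X\]
is a quasi-isometric embedding. In particular, $\Map(H)$ does not embed quasi-isometrically into $X$.
\end{theo}

No equivariance is required of $f$. The theorem applies to finite products of geodesic hyperbolic spaces, to hierarchically hyperbolic spaces, and to symmetric spaces and Euclidean buildings. Thus for $g\geq 4$, no map whatsoever embeds $\Map(H)$ quasi-isometrically into the mapping class group of a surface of finite type.

Formulas with infinitely many terms lead to Banach spaces. Following Globevnik \cite{Gl75}, a complex Banach space is \emph{complex uniformly convex} if for every $\epsilon>0$ there is a number $\delta(\epsilon)>0$ with the following property. If $\|P+\zeta V\|\leq 1$ for all $\zeta\in\mathbb C$ with $|\zeta|\leq 1$, and if $\|V\|\geq \epsilon$, then $\|P\|\leq 1-\delta(\epsilon)$. Examples are $L^1$ \cite{Gl75} and, by a theorem of Haagerup, the trace class and all other duals of $C^*$-algebras \cite{DGT84}.

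\begin{theo}\label{banach}
Let $g\geq 5$ and let $X$ be a complex uniformly convex Banach space. Then there is no map $f:\Map(H)\to X$ for which $(\pi,f)$ is a quasi-isometric embedding.
\end{theo}

Every $\ell^1$-sum of trees embeds isometrically into an $L^1$-space. Hence for $g\geq 5$ the word metric is not comparable to any finite or infinite sum of distances in trees, with or without an additional term from $\Out(F_g)$. Our method does not decide Theorem \ref{cat} for $g=3$ or Theorem \ref{banach} for $g=3,4$.

The proofs need a lower bound for the word length of elements of $\Tw(H)$. This bound also strengthens the first part of Theorem \ref{known}.

\begin{theo}\label{distortion}
For $g\geq 2$ the diagonal homomorphism
\[\Map(H)\to \Mod(\partial H)\times \Out(F_g)\]
is exponentially distorted. The distortion is realized by Dehn twists about boundaries of disks.
\end{theo}

The obstruction comes from sliding handles along a simple closed curve on the boundary of a solid torus in $H$. For a fixed curve, commuting slides span flats which are undistorted in $\Mod(\partial H)$. We use instead a sequence of curves, each of which is close to a high multiple of the previous one. The same configuration of flats then appears at all scales. For a Lipschitz map we select a scale and a place where one slide is stretched almost maximally. Convexity of the target shows that adding further slides decreases a Lipschitz function by a definite amount. The lantern relation allows us to do this arbitrarily often within a bounded set, which is absurd.

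Several ingredients have predecessors. Conjugates of slides by mapping classes outside $\Map(H)$ are used in \cite{HH12}. Gersten \cite{Ge94} used conjugacies between commuting Nielsen automorphisms to exclude geometric actions on CAT(0) spaces. The selection of an extremal scale is familiar from Laakso's graphs \cite{LP01} and from coarse differentiation \cite{EFW12}.

Section \ref{slides} collects the relations between handle slides. In Section \ref{twists} we bound the length of twists about long disks, prove Theorem \ref{distortion}, and construct the chains of slides which are used later. Theorem \ref{cat} is proved in Section \ref{cones} and Theorem \ref{banach} in Section \ref{complex}.

\section{Handle slides along a torus}\label{slides}

This section introduces the subgroup of $\Map(H)$ in which all of our computations take place. Mapping classes are composed from right to left, and $T_c$ is the positive Dehn twist about the curve $c$.

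Let $g\geq 2$. Cut $H$ along a separating disk into a solid torus $U$ and a handlebody $H'$ of genus $g-1$. This divides $\partial H$ into a one-holed torus $Y\subset \partial U$ and a surface $\Sigma\subset \partial H'$. Let $B<\Map(H)$ be the group of classes of homeomorphisms which are the identity on $U$. Choose simple closed curves $a,b\subset Y$ which meet once and such that $b$ bounds a disk in $U$. The twists
\[s=T_a,\qquad t=T_b\]
commute with $B$, and $t\in \Tw(H)$. Choose a point $*\in\partial \Sigma$ and an arc $\alpha\subset Y-b$ from $a$ to $*$ which meets $a$ only in its endpoint.

A \emph{disk loop} is a simple loop $p$ in $\Sigma$, based at $*$, which is contractible in $H'$. We consider such loops up to based homotopy. The directions at $*$ which point into $\Sigma$ form an interval. We fix an order on it and orient each disk loop so that its initial end precedes its terminal end. The \emph{inner side} of $p$ is the side containing the sector between these two ends. Pushing $p$ to its inner side yields a curve $\delta_p$ which bounds a disk in $H'$. We write $T_p\in B\cap \Tw(H)$ for the twist about $\delta_p$.

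A tuple $(p_1,\dots,p_k)$ of disk loops is \emph{ordered} if the loops meet only at $*$ and both ends of $p_l$ precede both ends of $p_{l+1}$ for each $l$. Then for every nonempty set $I\subset\{1,\dots,k\}$, the product $p_I$ of the loops $p_l$ $(l\in I)$, taken in increasing order, is again a disk loop. The tuple is \emph{independent} if the classes of the $p_l$ in $H_1(\Sigma;\mathbb Z/2\mathbb Z)$ are linearly independent. A single loop is independent if and only if it is non-separating.

The group $B$ acts transitively on non-separating disk loops. Namely, such a loop is determined by a side of a non-separating disk in $H'$ and an arc from $*$ to this side. The group $B$ is transitive on such sides, and after cutting along the disk, any two such arcs are related by pushing the resulting spot (compare Theorem 4 of \cite{H23}).

For a disk loop $p$, a regular neighborhood of $a\cup\alpha\cup p$ is a pair of pants. Two of its boundary curves are isotopic to $a$ and $\delta_p$. We call the third one $a_p$. It is disjoint from $a$ and meets $b$ once. Put
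\[x(p)=T_{a_p}s^{-1},\qquad y(p)=t\,x(p)\,t^{-1}.\]
The class $x(p)$ slides one side of the disk bounded by $\delta_p$ once around $a$. Both $x(p)$ and $y(p)$ belong to $\Map(H)$, and they have the same image under $\pi$. For $\psi\in B$ we have
\[\psi x(p)\psi^{-1}=x(\psi p),\qquad \psi y(p)\psi^{-1}=y(\psi p).\]

Let $K<\Map(H)$ be generated by $B$ and all $x(p),y(p)$. For $k\geq 0$ and $u\in \Mod(\partial H)$ define
\[\theta_k(u)=s^{-k}t\,u\,t^{-1}s^{k}.\]
Note that $\theta_k$ fixes every element of $B$.

\begin{lemma}\label{relations}
\begin{enumerate}
\item For $x=x(p)$ and $y=y(p)$ we have
\[\theta_k(x)=x^ky,\qquad \theta_k(y)=x^kyx^{k-1}y.\]
In particular, $\theta_k(K)\subset K$.
\item For one of the two orders of the directions at $*$, every ordered pair $(p,q)$ satisfies
\[x(p)x(q)=x(pq)\,T_pT_qT_{pq}^{-1}.\]
\end{enumerate}
\end{lemma}
\begin{proof}
The twists $s$, $t$ and $s'=T_{a_p}$ satisfy the relations of the standard generators of the braid group on four strands. The first part describes the classical action on its free normal subgroup of rank two. Explicitly, $s$ commutes with $x$, and
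\[sys^{-1}=sts'(s^{-1}t^{-1}s^{-1})=s(ts't^{-1})s^{-1}t^{-1}
=s(s')^{-1}ts's^{-1}t^{-1}=x^{-1}y.\]
Hence $s^{-k}ys^k=x^ky$. Conjugating $x$ by the two sides of $tst=sts$ gives $y^{-1}(tyt^{-1})=x^{-1}y$, that is, $tyt^{-1}=yx^{-1}y$. Both formulas follow.

For the second part, a regular neighborhood of $a\cup\alpha\cup p\cup q$ is a four-holed sphere with boundary curves $a,a_{pq},\delta_p,\delta_q$. The lantern relation \cite{FM12} reads
\[T_{a_p}T_{a_q}T_{pq}=s\,T_{a_{pq}}T_pT_q,\]
possibly with $T_{a_p}$ and $T_{a_q}$ exchanged. Reversing the order at $*$ exchanges these two cases. Since $s$ commutes with all terms, the claim follows.
\end{proof}

From now on we use the order from the second part of the lemma.

Let $(p_1,\dots,p_k)$ be ordered and write $P_l=p_1\cdots p_l$. The \emph{slides} of this tuple are the elements
\[u_1=x(p_1),\qquad u_l=x(P_{l-1})^{-1}x(P_l)\quad (2\leq l\leq k).\]
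They move the $k$ spots around $a$ in parallel lanes. The curves $a,a_{P_1},\dots,a_{P_k}$ can be realized disjointly, so the slides commute. Put $u_I=\prod_{l\in I}u_l$. The next lemma says that up to $B$, moving any set of spots is the same as moving a single one.

\begin{lemma}\label{lanes}
\begin{enumerate}
\item For every nonempty set $I$ we have $u_I\in x(p_I)B$.
\item If $I,I'$ are disjoint and nonempty, then there is a disk loop $q$ such that $(p_I,q)$ is ordered and $p_Iq=p_{I\cup I'}$. If $(p_1,\dots,p_k)$ is independent, then so is $(p_I,q)$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $J\subset\{1,\dots,l\}$ and $m>l$, then $\delta_{p_J}$ is disjoint from $a\cup \alpha\cup p_m$. Hence $T_{p_J}$ commutes with $x(p_m)$. By Lemma \ref{relations}(2), $u_l$ is the product of $x(p_l)$ with twists of this form and their inverses. Moving these twists to the right shows that $u_I\in \bigl(\prod_{l\in I}x(p_l)\bigr)B$, with the factors in increasing order. Now combine the factors from left to right with Lemma \ref{relations}(2), moving the new twists to the right after each step. This proves (1).

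In an ordered tuple, two consecutive loops $p,p'$ can be replaced by $p',(p')^{-1}pp'$. The result is ordered and has the same product. Apply such moves to $(p_l)_{l\in I\cup I'}$ until the loops with index in $I$ come first, and let $q$ be the product of the remaining loops. As $q$ is homologous to $p_{I'}$, this proves (2).
\end{proof}

Finally, let $n\geq 2$ and put $\theta=\theta_n$. By Lemma \ref{relations}, the elements $\theta^j(x(p))$ and $\theta^j(y(p))$ are given by positive words in $x(p),y(p)$ which do not depend on $p$. Their lengths $\ell_j,\ell_j'$ satisfy $\ell_0=\ell_0'=1$ and
\[\ell_{j+1}=n\ell_j+\ell_j',\qquad \ell_{j+1}'=(2n-1)\ell_j+2\ell_j'.\]
Consequently
\begin{equation}\label{lengths}
\ell_j'\leq 2\ell_j,\qquad n\ell_j\leq \ell_{j+1}\leq (n+2)\ell_j,\qquad
\pi\bigl(\theta^j(x(p))\bigr)=\pi(x(p))^{\ell_j}.
\end{equation}

\section{Twists about long disks}\label{twists}

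We now show that a Dehn twist about a disk which winds many times around $U$ has large word length, although it acts trivially on $F_g$.

An ordered pair $(v,\bar v)$ is a \emph{handle pair} if its two loops are obtained by joining $*$ to the two sides of one non-separating disk in $H'$. Then $\delta_{v\bar v}$ bounds a disk which cuts off a solid torus. There is a basis $e_0,\dots,e_{g-1}$ of $F_g$ such that $e_0$ generates $\pi_1(U)$, the remaining elements generate $\pi_1(H')$, and $e_1$ generates the fundamental group of this solid torus. The class $x(v)$ slides one foot of the handle $e_1$ along $e_0$. Thus for suitable orientations, $\pi(x(v))$ is represented by the automorphism which maps $e_1$ to $e_0e_1$ and fixes the other generators.

\begin{proposition}\label{longtwist}
There are constants $c,C>0$ with the following property. Let $(v,\bar v)$ be a handle pair, let $L\in \mathbb Z$, and let $\gamma\in\Map(H)$ be such that $\pi(\gamma)=\pi(x(v))^L$. Then
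\[|\gamma T_{v\bar v}\gamma^{-1}|\geq c|L|-C.\]
\end{proposition}
\begin{proof}
Replacing $e_0$ by its inverse if necessary, we may assume that $L\geq 1$. For $w\in F_g$ let $\rho(w)$ be the word length in $\Aut(F_g)$ of conjugation by $w$. The group $\Aut(F_g)$ embeds into $\Out(F_{g+1})$, and infinite cyclic subgroups of the latter are undistorted \cite{A02}. Hence $\rho(e_0^k)\geq c_0|k|$ for some $c_0>0$. Moreover, an automorphism of word length $l$ changes $\rho$ by at most $2l$.

Fix a finite generating set of $\pi_1(\partial H)$. The \emph{spread} of a word in these generators is the maximum of $\rho$ over the images in $F_g$ of its subwords. The spread $\sigma(\beta)$ of a closed curve $\beta$ is the smallest spread of a word which represents its free homotopy class.

Represent a generator of $\Map(H)$ by an automorphism of $\pi_1(\partial H)$. It induces an automorphism of $F_g$. Apply it to a word letter by letter. Every subword of the result is the image of a subword of the original word, up to a bounded number of letters at each end. So the spread increases by at most a constant, and we obtain
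\begin{equation}\label{spread}
\sigma(\psi(b))\leq \sigma(b)+C_0|\psi|\qquad \text{for all }\psi\in\Map(H).
\end{equation}

Let $\tilde S$ be the boundary of the universal cover of $H$. This is a planar surface whose space of ends is $\partial F_g$. A simple closed curve in $\tilde S$ divides the ends into two sets. If for two such curves all four intersections of these sets are nonempty, then their geometric intersection number is positive.

The curve $b$ has lifts $b_k=e_0^kb_0$ $(k\geq 0)$, where $b_k$ separates the infinite reduced words beginning with $e_0^{k+1}$ from the other ones. The curve $\delta_{v\bar v}$ has a lift which separates $e_1^{\pm\infty}$ from $e_0^{\pm\infty}$. Therefore $\gamma(\delta_{v\bar v})$ has a lift $\tilde\delta$ which separates
\[(e_0^Le_1)^{\infty},\ (e_1^{-1}e_0^{-L})^{\infty}\qquad\text{from}\qquad e_0^{\infty},\ e_0^{-\infty}.\]
It follows that $i(\tilde\delta,b_k)>0$ for $0\leq k\leq L-1$.

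The class $\psi=\gamma T_{v\bar v}\gamma^{-1}$ is the twist about $\gamma(\delta_{v\bar v})$. A lift $\tilde b$ of $\psi(b)$ is obtained from $b_0$ by positive twists about the finitely many lifts $\tilde\delta_1,\dots,\tilde\delta_m$ of this curve which meet $b_0$. One of them is $\tilde\delta$. Proposition 3.4 of \cite{FM12}, applied in a large compact subsurface, states that
\[\Bigl|\,i(\tilde b,b_k)-\sum_l i(b_0,\tilde\delta_l)\,i(\tilde\delta_l,b_k)\Bigr|\leq i(b_0,b_k)=0.\]
Thus $\tilde b$ has an essential intersection with both $b_0$ and $b_{L-1}$.

Any word representing $\psi(b)$ lifts to a loop which is freely homotopic to $\tilde b$, and this loop meets $b_0$ and $b_{L-1}$. So the word has a subword whose image in $F_g$ is $we_0^{\pm(L-1)}w'$, with $w,w'$ in a fixed finite set. This gives $\sigma(\psi(b))\geq c_0L-C_1$, and the proposition follows from (\ref{spread}).
\end{proof}

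\begin{proof}[Proof of Theorem \ref{distortion}]
Take $n=2$ and a handle pair $(v,\bar v)$. Put $\gamma_j=\theta^j(x(v))$. The twist $\gamma_jT_{v\bar v}\gamma_j^{-1}$ is trivial in $\Out(F_g)$, and its length in $\Mod(\partial H)$ is at most linear in $j$. By (\ref{lengths}) and Proposition \ref{longtwist}, its length in $\Map(H)$ is at least $c2^j-C$. The exponential upper bound follows from Theorem \ref{known}.
\end{proof}

Let $(p_1,\dots,p_k)$ be ordered and independent. We call $u\in K$ an \emph{outer slide} for this tuple if it is the last slide of an ordered independent tuple of the form $(p_1,\dots,p_k,r,v)$. The following lemma is the only place where the assumptions on the genus enter.

\begin{lemma}\label{chain}
Let $(p_1,\dots,p_k)$ be ordered and independent, with $g\geq k+3$. There is a sequence $(c_m)_{m\geq 0}$ in $K$ such that each $c_m$ commutes with the slides of this tuple and equals $x(p)$ for a non-separating loop $p$. Furthermore, for each $m$ there are outer slides $u,\bar u,u',\bar u'$ and a number $C_m$ such that for all $N\geq 1$:
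\begin{enumerate}
\item $c_{m+1}^N=c_m^Nu^N\bar u^N=c_m^N(u')^N(\bar u')^N$.
\item For all $n\geq 2$ and $j\geq 0$, the element $\theta^j(u^{-N}(u')^N)$ lies in $\Tw(H)$, and its word length is at least $cN\ell_j-C_m$. Here $c$ is the constant from Proposition \ref{longtwist}.
\end{enumerate}
\end{lemma}
\begin{proof}
An ordered independent tuple of length at most $g-2$ can be extended by a handle pair $(v,\bar v)$ so that it stays ordered and so that its extension by $v$ is independent. Namely, cutting $H'$ along the disks of the tuple leaves a connected handlebody of positive genus. It contains a non-separating disk which misses the spots, the loops and $U$. Join the two sides of this disk to $*$ by disjoint arcs which arrive after the given loops.

This observation first yields a loop $r_0$ such that $(p_1,\dots,p_k,r_0)$ is ordered and independent. Assume that $r_m$ has the same property. Since $k+1\leq g-2$, we can extend to an ordered tuple
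\[(p_1,\dots,p_k,r_m,v,\bar v)\]
as above. Put $r_{m+1}=r_mv\bar v$. This loop is homologous to $r_m$, so the induction continues. Define $c_m=x(p_1\cdots p_kr_m)$.

Let $u,\bar u$ be the last two slides of the displayed tuple. They are outer slides, defined by the pairs $(r_m,v)$ and $(r_mv,\bar v)$. The elements $c_m,u,\bar u$ commute, and their product is $c_{m+1}$. The twist $T=T_{v\bar v}$ fixes the loops $p_1,\dots,p_k,r_m,r_{m+1}$. Hence it commutes with $c_m$ and $c_{m+1}$, and
\[u'=TuT^{-1},\qquad \bar u'=T\bar uT^{-1}\]
are outer slides as well. This shows (1).

Put $\gamma=\theta^j(u)^{-N}$. Then $\theta^j(u^{-N}(u')^N)=(\gamma T\gamma^{-1})T^{-1}\in \Tw(H)$. By Lemma \ref{relations}(2) we have $u\in x(v)(B\cap\Tw(H))$, so (\ref{lengths}) gives $\pi(\gamma)=\pi(x(v))^{-N\ell_j}$. Now (2) follows from Proposition \ref{longtwist}.
\end{proof}

\section{Asymptotic cones and CAT(0) spaces}\label{cones}

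The purpose of this section is to prove Theorem \ref{cat}. We begin with a limiting construction which is also used in Section \ref{complex}. It makes all elements of $B$ negligible.

Let $X$ be a metric space and assume that $(\pi,f):\Map(H)\to\Out(F_g)\times X$ is a quasi-isometric embedding. Fix a non-principal ultrafilter $\omega$ on $\mathbb N$. Let $\Gamma$ be the group of all sequences $\gamma=(\gamma_\nu)_{\nu\geq 1}$ in $\Map(H)$ with $|\gamma_\nu|=O(\nu)$. The function
\[|\gamma|_\omega=\lim\nolimits_\omega |\gamma_\nu|/\nu\]
defines a left invariant pseudometric on $\Gamma$. The map $f$ induces a Lipschitz map $F$ from $\Gamma$ to the asymptotic cone $X_\omega=\lim_\omega(X,d/\nu,f(1))$. If all terms of $\gamma'\in\Gamma$ lie in $\Tw(H)$, then $d(F(\gamma),F(\gamma\gamma'))$ is at least a fixed positive multiple of $|\gamma'|_\omega$.

The number $n\geq 2$ in the definition of $\theta$ will be chosen at the very end. \emph{From now on, $C$ denotes positive constants which depend only on $H$, $X$ and $f$.} Their value may change from line to line, but they do not depend on $n$. The same convention applies to the notation $O(\cdot)$.

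Let $J(\nu)$ be the largest index with $\ell_{J(\nu)}\leq \nu$. For $j\geq 0$ and $h\in K$ put
\[\iota_j(h)=\bigl(\theta^{J(\nu)+j}(h)\bigr)_{\nu},\qquad
\lambda_j=\lim\nolimits_\omega \ell_{J(\nu)+j}/\nu.\]
By (\ref{lengths}) we have $0<\lambda_j<\infty$, the map $\iota_j$ is a homomorphism $K\to\Gamma$, and
\begin{equation}\label{scales}
\iota_{j+1}=\iota_j\circ\theta,\qquad n\lambda_j\leq\lambda_{j+1}\leq (n+2)\lambda_j.
\end{equation}
Write $|h|_j=|\iota_j(h)|_\omega/\lambda_j$.

\begin{lemma}\label{cone}
\begin{enumerate}
\item $|\psi|_j=0$ for all $\psi\in B$.
\item $|x(p)|_j\leq C$ and $|y(p)|_j\leq C$ for all non-separating disk loops $p$.
\item There is a number $\kappa>0$, independent of $n$, such that all pairs $u,u'$ from Lemma \ref{chain} satisfy
\[d\bigl(F(\gamma\,\iota_j(u)^N),F(\gamma\,\iota_j(u')^N)\bigr)\geq \kappa N\lambda_j\]
for all $\gamma\in\Gamma$, $j\geq 0$ and $N\geq 1$.
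\end{enumerate}
\end{lemma}
\begin{proof}
The sequence $\iota_j(\psi)$ is constant, which shows (1). For one fixed loop, (2) follows from (\ref{lengths}). It then holds with the same constant for all non-separating loops, by (1) and transitivity of $B$. Part (3) follows from Lemma \ref{chain}(2), since $C_m$ disappears in the limit.
\end{proof}

By Lemma \ref{lanes}, we also have $|u|_j\leq C$ for every slide $u$ of an independent tuple.

\begin{proof}[Proof of Theorem \ref{cat}]
Suppose that $(\pi,f)$ is a quasi-isometric embedding. If $X$ is CAT(0), then so is $X_\omega$. If $X$ is a geodesic coarse median space of finite rank, then by results of Bowditch, $X_\omega$ is bilipschitz equivalent to a complete connected median metric space of finite rank \cite{Bo18}, and such a space is bilipschitz equivalent to a CAT(0) space \cite{Bo16}. The cone does not depend on $n$, so we may assume that $X_\omega$ is CAT(0).

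\smallskip\noindent
\emph{Step 1: An almost extremal line.}
Let $M_j\leq C$ be the supremum of
\[d\bigl(F(\gamma),F(\gamma\,\iota_j(x(p)))\bigr)/\lambda_j\]
over all $\gamma\in\Gamma$ and all non-separating $p$. As these numbers are nonnegative, there is an index $j$ with $M_{j+1}\geq M_j-1/n$. Write $M=M_j$, and choose $\gamma$ and $p$ so that for $z=x(p)$ we have
\[d\bigl(F(\gamma),F(\gamma\,\iota_{j+1}(z))\bigr)\geq (M-2/n)\lambda_{j+1}.\]
Put $\Phi(h)=F(\gamma\,\iota_j(h))$ for $h\in K$, and divide the metric of $X_\omega$ by $\lambda_j$. Then $d(\Phi(h),\Phi(hh'))\leq C|h'|_j$ for all $h,h'\in K$. Since $\theta(z)=z^ny(p)$, we deduce from (\ref{scales}) that
\[d(\Phi(1),\Phi(z^n))\geq nM-C.\]
Let $\beta=-d(\,\cdot\,,\Phi(z^n))$. This is a concave one-Lipschitz function on $X_\omega$, and
\begin{equation}\label{progress}
\beta(\Phi(z^nh))-\beta(\Phi(h))\geq nM-C(1+|h|_j).
\end{equation}
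Define
\[\phi(h)=\frac1n\sum_{k=0}^{n-1}\beta(\Phi(z^kh)).\]
Clearly $|\phi(h)-\phi(1)|\leq C|h|_j$.

\smallskip\noindent
\emph{Step 2: Outer slides decrease $\phi$.}
Let $h\in K$ commute with $z$, and let $u$ be an outer slide for $(p)$. Consider the points
\[A_0=\Phi(z^kh),\qquad A_1=\Phi(z^{k+1}h),\qquad A_2=\Phi(z^{k+1}hu).\]
By Lemma \ref{lanes} we have $zu\in x(p')B$ for a non-separating loop $p'$. So both $A_1$ and $A_2$ are at distance at most $M$ from $A_0$. If $A$ is their midpoint, then the CAT(0) inequality gives $d(A_0,A)^2\leq M^2-d(A_1,A_2)^2/4$. As $M\leq C$, we obtain
\[\tfrac12\bigl(\beta(A_1)+\beta(A_2)\bigr)\leq\beta(A)\leq \beta(A_0)+M-d(A_1,A_2)^2/C.\]
Average over $0\leq k<n$. By (\ref{progress}), applied to $h$ and to $hu$, the average of the left hand side is at least
\[\tfrac12\bigl(\phi(h)+\phi(hu)\bigr)+M-C(1+|h|_j)/n.\]
Therefore
\begin{equation}\label{drift}
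\phi(hu)-\phi(h)\leq \frac{C(1+|h|_j)}{n}-\frac{1}{Cn}\sum_{k=1}^{n}d\bigl(\Phi(z^kh),\Phi(z^khu)\bigr)^2.
\end{equation}

\smallskip\noindent
\emph{Step 3: The contradiction.}
Since $g\geq 4$, Lemma \ref{chain} applies to the tuple $(p)$. The elements $h_m=c_0^{-1}c_m$ commute with $z$, and $|h_m|_j\leq C$ for all $m$. Hence the sequence $\phi(h_m)$ is bounded.

On the other hand, $h_{m+1}=h_mu\bar u=h_mu'\bar u'$. Add the inequalities (\ref{drift}) for these four steps. By Lemma \ref{cone}(3), for each $k$ at least one of the points $\Phi(z^kh_mu)$, $\Phi(z^kh_mu')$ has distance at least $\kappa/2$ from $\Phi(z^kh_m)$. Thus
\[2\bigl(\phi(h_{m+1})-\phi(h_m)\bigr)\leq C/n-\kappa^2/C\qquad\text{for all }m.\]
If $n$ was chosen sufficiently large, the right hand side is negative. Then $\phi(h_m)\to-\infty$, a contradiction.
\end{proof}

\section{Triangles and complex convexity}\label{complex}

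In this last section we prove Theorem \ref{banach}. The space $L^1$ has no strict convexity along real lines, so an extremal line is not enough. We use instead an extremal triangle, whose sides are the three slides in a lantern relation. The two partial derivatives of $F$ on the triangle are combined into one complex derivative. Adding an outer slide to the first or to the second direction changes this derivative by $V$ or by $\pm iV$, for the same vector $V$. Complex convexity then takes the place of the CAT(0) inequality, in the following form.

\begin{lemma}\label{threepoints}
Let $X$ be complex uniformly convex, let $\epsilon,C>0$ and let $\xi\in\{i,-i\}$. There is a number $\eta>0$ with the following property. If $P$, $P+V$ and $P+\xi V$ have norm at most $E\leq C$, and if $\|V\|\geq\epsilon$, then
\[\|P+\tfrac13(1+\xi)V\|\leq E-\eta.\]
\end{lemma}
\begin{proof}
The triangle in $\mathbb C$ with vertices $0,1,\xi$ contains the disk of radius $1/5$ about its barycenter. Moreover $E\geq \epsilon/2$. So we can take $\eta=\frac{\epsilon}{2}\,\delta(\frac{\epsilon}{5C})$.
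\end{proof}

Suppose that $g\geq 5$, that $X$ is complex uniformly convex and that $(\pi,f)$ is a quasi-isometric embedding. We may assume that $f(1)=0$. Then $X_\omega$ is a Banach space ultrapower of $X$, and hence it is complex uniformly convex. We keep the notation $\Gamma,F,\iota_j,\lambda_j,|\cdot|_j$ and the convention on constants from Section \ref{cones}.

A pair $(w,z)\in K\times K$ is a \emph{triangle} if there is an ordered independent pair $(p,q)$ with $w\in x(p)B$ and $wz\in x(pq)B$. By Lemma \ref{relations}(2), we then have $z\in Bx(q)B$. Lemma \ref{lanes} shows that for an ordered independent tuple,
\begin{equation}\label{triangles}
(u_I,u_{I'})\text{ is a triangle whenever $I,I'$ are disjoint and nonempty.}
\end{equation}

For $j\geq 1$, $\gamma\in\Gamma$ and $w\in K$ define
\[\mu_j(\gamma,w)=\frac{1}{n\lambda_j}\sum_{k=0}^{n-1}F\bigl(\gamma\,\iota_{j-1}(\theta_k(w))\bigr).\]
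Since $\theta_k(x(p))=x(p)^ky(p)$, we think of this as the rescaled mean of $F$ along the side from $\gamma$ to $\gamma\,\iota_j(w)$. If $w\in Bx(p)B$ with $p$ non-separating, then Lemma \ref{cone} and (\ref{scales}) give
\begin{equation}\label{mean}
\|\mu_j(\gamma,w)-F(\gamma)/\lambda_j\|\leq C.
\end{equation}
For a triangle $(w,z)$ and $\xi\in\{i,-i\}$ put
\[G_j^\xi(\gamma;w,z)=2\bigl(\mu_j(\gamma\,\iota_j(w),z)-\mu_j(\gamma,wz)\bigr)+2\xi\bigl(\mu_j(\gamma,wz)-\mu_j(\gamma,w)\bigr).\]
This is the derivative $\partial_1+\xi\partial_2$ of the affine function which takes the three mean values at the midpoints of the sides, as in the finite elements of Crouzeix and Raviart \cite{CR73}. Let $E_j$ be the supremum of $\|G_j^\xi(\gamma;w,z)\|$ over all $\gamma$, all triangles and both values of $\xi$. By (\ref{mean}) we have $E_j\leq C$.

For a function $\Psi:K\to X_\omega$ and $w\in K$, write $\Delta_w\Psi(h)=\Psi(hw)-\Psi(h)$.

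\begin{lemma}\label{square}
Let $w,z\in K$ commute, and assume that both $(w,z)$ and $(z,w)$ are triangles. Fix $j\geq 1$ and $\gamma\in \Gamma$, and for $u,h\in K$ put $\Phi_u(h)=\mu_j(\gamma\,\iota_j(h),u)$. Then
\[\|\Delta_w\Phi_z(h)+\xi\Delta_z\Phi_w(h)\|\leq E_j\]
for all $h\in K$ and $\xi\in\{i,-i\}$.
\end{lemma}
\begin{proof}
Write $\gamma'=\gamma\,\iota_j(h)$. We have
\begin{align*}
\tfrac12G_j^{\xi}(\gamma';w,z)&=\Phi_z(hw)-\Phi_{wz}(h)+\xi\bigl(\Phi_{wz}(h)-\Phi_w(h)\bigr),\\
\tfrac{\xi}{2}G_j^{-\xi}(\gamma';z,w)&=\xi\bigl(\Phi_w(hz)-\Phi_{wz}(h)\bigr)+\Phi_{wz}(h)-\Phi_z(h).
\end{align*}
The sum of the right hand sides is the vector in the statement.
\end{proof}

\begin{proof}[Proof of Theorem \ref{banach}]
We use two integer parameters $R\geq 1$ and $n$, and we put $N=R^2$. The constants $C$ depend on neither of them.

\smallskip\noindent
\emph{Step 1: An almost extremal triangle.}
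Choose $j\geq 1$ with $E_{j+1}\geq E_j-1/n$ and write $E=E_j$. For $\psi,\psi'\in B$ we have $\mu_{j+1}(\gamma,\psi u\psi')=\mu_{j+1}(\gamma\psi,u)$. Hence the supremum $E_{j+1}$ can be taken over triangles of the form $(x(p),x(q))$. Choose $\gamma$, $\xi$ and an ordered independent pair $(p,q)$ so that
\[G=G^\xi_{j+1}(\gamma;x(p),x(q))\quad\text{satisfies}\quad \|G\|\geq E-2/n.\]
Let $w=x(p)$ and $z=x(p)^{-1}x(pq)$ be the two commuting slides of $(p,q)$. Put
\[\Phi(h)=F(\gamma\,\iota_j(h))/\lambda_j,\qquad \nabla=\Delta_w+\xi\Delta_z.\]

By Lemma \ref{relations} we have $x(q)\in x(p)^{-1}x(pq)B$, and therefore
\[\theta_k(x(p))=w^ky(p),\qquad \theta_k(x(p)x(q))\in w^kz^ky(pq)B,\]
\[\theta(x(p))\,\theta_k(x(q))\in w^nz^ky(pq)B.\]
Omitting the factors $y(p)$ and $y(pq)$ changes the value of $\Phi$ by at most $C$. Using (\ref{scales}) we find
\[G=\frac{2\lambda_j}{n\lambda_{j+1}}\sum_{k=0}^{n-1}\Bigl(\Phi(w^nz^k)-\Phi(w^kz^k)+\xi\bigl(\Phi(w^kz^k)-\Phi(w^k)\bigr)\Bigr)+O(1/n).\]
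Let $\mathcal T$ be the family of the $n(n+1)/2$ elements $w^kz^l$ with $0\leq l\leq k<n$. Up to $n$ bounded terms, the above sum equals $\sum_{\tau\in\mathcal T}\nabla\Phi(\tau)$. Denote by $\langle\Psi\rangle(h)$ the average of $\Psi(\tau h)$ over $\tau\in\mathcal T$. We conclude that
\[G=\langle\nabla\Phi\rangle(1)+O(1/n).\]
So there is a real linear functional $\Lambda$ of norm at most one on $X_\omega$ such that $\Lambda\langle\nabla\Phi\rangle(1)\geq E-C/n$.

Suppose that $h\in K$ commutes with $w$ and $z$. The function $\tau\mapsto\Phi(\tau h)-\Phi(\tau)$ is bounded by $C|h|_j$. Summing its differences along the rows and columns of $\mathcal T$ leaves only $O(n)$ boundary terms. Thus
\begin{equation}\label{progress2}
\Lambda\langle\nabla\Phi\rangle(h)\geq E-C(1+|h|_j)/n.
\end{equation}
Define
\[\phi(h)=\Lambda\bigl(\tfrac13(1+\xi)\langle\Phi\rangle(h)\bigr).\]
Again we have $|\phi(h)-\phi(1)|\leq C|h|_j$.

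\smallskip\noindent
\emph{Step 2: Outer slides decrease $\phi$.}
Let $u$ be an outer slide for $(p,q)$. The elements $w,z,u$ commute. By (\ref{triangles}), Lemma \ref{square} applies to each of the pairs
\[(w,z),\qquad (wu,z),\qquad (w,zu).\]
Let $A\Psi(h)$ be the average of $\Psi(hw^{k_1}z^{k_2}u^{k_3})$ over $0\leq k_1,k_2,k_3<R$. If $\Psi$ is bounded and $e$ is one of $w,z,wu,zu$, then
\begin{equation}\label{smoothing}
\|A\Delta_e\Psi\|\leq 4\sup\|\Psi\|/R.
\end{equation}
Put $P=A\nabla\Phi$ and $V=A\Delta_u\Phi$. Note that $\|V\|\leq C$.

Average the three inequalities from Lemma \ref{square} with $A$. By (\ref{mean}) and (\ref{smoothing}), we can then replace each of $\Phi_w,\Phi_z,\Phi_{wu},\Phi_{zu}$ by $\Phi$, with an error of at most $C/R$. Furthermore,
\[\Delta_{wu}=\Delta_w+\Delta_u+\Delta_w\Delta_u,\qquad \Delta_{zu}=\Delta_z+\Delta_u+\Delta_z\Delta_u.\]
Since $\|\Delta_u\Phi\|\leq C$, the second order terms also contribute at most $C/R$. We obtain at every point of $K$
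\[\|P\|,\ \|P+V\|,\ \|P+\xi V\|\ \leq\ E+C/R.\]
Let $\chi$ be the characteristic function of the set where $\|V\|\geq\kappa/4$. Lemma \ref{threepoints} and convexity of the norm give a number $\eta>0$, independent of $n$ and $R$, with
\begin{equation}\label{pointwise}
\Lambda(P)+\Lambda\bigl(\tfrac13(1+\xi)V\bigr)\leq E+C/R-\eta\chi.
\end{equation}

Now let $h$ commute with $w$ and $z$, and assume that $|h|_j\leq CN$. As $\|A\Phi-\Phi\|\leq CR$, we have
\begin{equation}\label{telescope}
\sum_{l=0}^{N-1}V(\tau hu^l)=\Phi(\tau hu^N)-\Phi(\tau h)+O(R).
\end{equation}
Let $\chi(h,u)\in[0,1]$ be the average of $\chi$ over the points $\tau hu^l$ with $\tau\in\mathcal T$ and $0\leq l<N$. Average (\ref{pointwise}) over the same points. By (\ref{progress2}), the average of $\Lambda(P)$ is at least $E-CN/n$. Together with (\ref{telescope}) and $N=R^2$, this yields
\begin{equation}\label{drift2}
\frac{\phi(hu^N)-\phi(h)}{N}\leq \frac CR+\frac{CN}{n}-\eta\,\chi(h,u).
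\end{equation}
Taking norms in (\ref{telescope}) also shows that
\begin{equation}\label{fraction}
\frac{1}{|\mathcal T|}\sum_{\tau\in\mathcal T}\frac{\|\Phi(\tau hu^N)-\Phi(\tau h)\|}{N}\leq\frac\kappa4+C\chi(h,u)+\frac CR.
\end{equation}

\smallskip\noindent
\emph{Step 3: The contradiction.}
Since $g\geq 5$, Lemma \ref{chain} applies to $(p,q)$. The elements $h_m=c_0^{-N}c_m^N$ commute with $w$ and $z$, and $|h_m|_j\leq CN$ for all $m$. So the sequence $\phi(h_m)$ is bounded. For each $m$ we have
\[h_{m+1}=h_mu^N\bar u^N=h_m(u')^N(\bar u')^N.\]
By Lemma \ref{cone}(3), $\|\Phi(\tau h_mu^N)-\Phi(\tau h_m(u')^N)\|\geq\kappa N$ for all $\tau$. Adding the inequalities (\ref{fraction}) for $u$ and $u'$ gives
\[\chi(h_m,u)+\chi(h_m,u')\geq \kappa/C-C/R.\]
Adding the inequalities (\ref{drift2}) for the four steps, we arrive at
\[\frac{2\bigl(\phi(h_{m+1})-\phi(h_m)\bigr)}{N}\leq\frac CR+\frac{CR^2}{n}-\frac{\eta\kappa}{C}\qquad\text{for all }m.\]
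The numbers $C,\eta,\kappa$ do not depend on $R$ or $n$. If we choose first $R$ and then $n$ sufficiently large, the right hand side is negative. Then $\phi(h_m)\to-\infty$, which is impossible.
\end{proof}

\begin{remark}
Theorems \ref{cat} and \ref{banach} also hold for handlebodies with any number of spots on the boundary. Place the spots in the disk $Y-(a\cup b\cup\alpha)$, outside the regular neighborhoods used in Section \ref{slides}. All relations are unchanged. The lower bound of Proposition \ref{longtwist} persists because forgetting the spots is a Lipschitz homomorphism.
\end{remark}

\begin{thebibliography}{AHHW25}

\bibitem[A02]{A02} E.~Alibegovi\'c, \emph{Translation lengths in $\Out(F_n)$}, Geom. Dedicata 92 (2002).

\bibitem[AHHW25]{AHHW25} N.~Andrew, S.~Hensel, S.~Hughes and R.~Wade, \emph{Problems on handlebody groups}, arXiv:2502.21177.

\bibitem[BHS19]{BHS19} J.~Behrstock, M.~Hagen and A.~Sisto, \emph{Hierarchically hyperbolic spaces II: Combination theorems and the distance formula}, Pacific J. Math. 299 (2019).

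\bibitem[BBF15]{BBF15} M.~Bestvina, K.~Bromberg and K.~Fujiwara, \emph{Constructing group actions on quasi-trees and applications to mapping class groups}, Publ. Math. IH\'ES 122 (2015).

\bibitem[BBF21]{BBF21} M.~Bestvina, K.~Bromberg and K.~Fujiwara, \emph{Proper actions on finite products of quasi-trees}, Ann. H. Lebesgue 4 (2021).

\bibitem[Bo16]{Bo16} B.~Bowditch, \emph{Some properties of median metric spaces}, Groups Geom. Dyn. 10 (2016).

\bibitem[Bo18]{Bo18} B.~Bowditch, \emph{Large-scale rigidity properties of the mapping class groups}, Pacific J. Math. 293 (2018).

\bibitem[C22]{C22} M.~Chesser, \emph{Stable subgroups of the genus 2 handlebody group}, Algebr. Geom. Topol. 22 (2022).

\bibitem[CR73]{CR73} M.~Crouzeix and P.-A.~Raviart, \emph{Conforming and nonconforming finite element methods for solving the stationary Stokes equations I}, RAIRO 7 (1973).

\bibitem[DGT84]{DGT84} W.~Davis, D.~Garling and N.~Tomczak-Jaegermann, \emph{The complex convexity of quasi-normed linear spaces}, J. Funct. Anal. 55 (1984).

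\bibitem[EFW12]{EFW12} A.~Eskin, D.~Fisher and K.~Whyte, \emph{Coarse differentiation of quasi-isometries I}, Ann. of Math. 176 (2012).

\bibitem[FM12]{FM12} B.~Farb and D.~Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem[Ge94]{Ge94} S.~Gersten, \emph{The automorphism group of a free group is not a CAT(0) group}, Proc. Amer. Math. Soc. 121 (1994).

\bibitem[Gl75]{Gl75} J.~Globevnik, \emph{On complex strict and uniform convexity}, Proc. Amer. Math. Soc. 47 (1975).

\bibitem[H23]{H23} U.~Hamenst\"adt, \emph{Spotted disk and sphere graphs II}, arXiv:2307.12331.

\bibitem[HH12]{HH12} U.~Hamenst\"adt and S.~Hensel, \emph{The geometry of the handlebody groups I: Distortion}, J. Topol. Anal. 4 (2012).

\bibitem[HH21]{HH21} U.~Hamenst\"adt and S.~Hensel, \emph{The geometry of the handlebody groups II: Dehn functions}, Michigan Math. J. 70 (2021).

\bibitem[He21]{He21} S.~Hensel, \emph{(Un)distorted stabilisers in the handlebody group}, J. Topol. 14 (2021).

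\bibitem[LP01]{LP01} U.~Lang and C.~Plaut, \emph{Bilipschitz embeddings of metric spaces into space forms}, Geom. Dedicata 87 (2001).

\bibitem[MM00]{MM00} H.~Masur and Y.~Minsky, \emph{Geometry of the complex of curves II: Hierarchical structure}, Geom. Funct. Anal. 10 (2000).

\bibitem[MS13]{MS13} H.~Masur and S.~Schleimer, \emph{The geometry of the disk complex}, J. Amer. Math. Soc. 26 (2013).

\bibitem[S77]{S77} S.~Suzuki, \emph{On homeomorphisms of a 3-dimensional handlebody}, Canad. J. Math. 29 (1977).

\end{thebibliography}

\end{document}
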